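\documentclass[a4paper]{article}
\usepackage{hyperref}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{remark}{Remark}[section]
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Wr}{\operatorname{Wr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bw}{\mathbf w}
\newcommand{\sT}{\mathsf T}
\newcommand{\sL}{\mathsf L}

\title{Instability of self-similar collapse and existence of discretely self-similar collapse for the three dimensional compressible Euler--Poisson equations}
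\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the gravitational collapse of a polytropic gas under the three dimensional compressible Euler--Poisson equations. For adiabatic index $\gamma$ slightly below $4/3$, we prove that no smooth self-similar collapse with a nondegenerate sonic point is stable, even under radial perturbations. The codimension of the instability tends to infinity as $\gamma\uparrow4/3$. This applies to Yahil's solution, the standard model of the collapse of a stellar core. We also construct collapsing solutions which are discretely self-similar but not self-similar.
\end{abstract}

\section{Introduction}

An inviscid gas moving under its own gravity obeys the Euler--Poisson equations
\begin{subequations}\label{ep}
\begin{align}
\varrho_t+\nabla\cdot(\varrho\mathbf u)&=0,\\
\varrho(\mathbf u_t+\mathbf u\cdot\nabla\mathbf u)+\nabla P&=-\varrho\nabla\Phi,\\
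\Delta\Phi&=\varrho .
\end{align}
\end{subequations}
Here $\varrho$ is the density, $\mathbf u$ the velocity and $\Phi$ the potential. After a choice of units, the polytropic pressure is
\[
P=\frac{\varrho^\gamma}{n+1},\qquad n=\frac1{\gamma-1}.
\]
All solutions in this paper are radial. We write $u$ for the radial velocity, and gravity is given by $\Phi_r=r^{-2}\int_0^r\varrho\,r'^2dr'$.

Local existence for a star with a physical vacuum boundary was studied by Gu and Lei \cite{GL}, and in spherical symmetry by Luo, Xin and Zeng \cite{LXZ}. The next question is how such a solution can end. For $1<\gamma<4/3$, the accepted picture is that the center of a collapsing star approaches a self-similar solution
\begin{equation}\label{ss}
\varrho=\tau^{-2}\rho(y),\qquad u=\tau^{1-\gamma}U(y),\qquad \tau=T-t,\qquad y=r/\tau^{2-\gamma}.
\end{equation}
Let $W=U+(2-\gamma)y$ be the velocity relative to the contracting frame, and let $c=(\rho^{1/n}/n)^{1/2}$ be the sound speed.

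\begin{definition}
A \emph{profile} is a smooth radial function $\rho>0$ and a smooth radial field $U$ for which \eqref{ss} solves \eqref{ep} in a neighborhood of $\{y\le y_*\}$. Here $y_*$ is a \emph{sonic point}: $W<c$ on $[0,y_*)$ and $W=c$ at $y_*$. The profile is \emph{regular} if $\kappa:=(W-c)'(y_*)>0$.

A number $\mu\in\mathbb C$ is a \emph{mode} if the linearized equations have a nonzero smooth radial solution $\tau^{-\mu}\big(\tau^{-2}\dot\rho(y),\tau^{1-\gamma}\dot U(y)\big)$ in a neighborhood of $\{y\le y_*\}$. A change of $T$ produces the mode $\mu=1$. A mode is \emph{growing} if $\Re\mu>0$ and $\mu\ne1$.
\end{definition}

The profile used in astrophysics was computed by Yahil \cite{Ya}. Its existence is a theorem of Guo, Had\v zi\'c, Jang and Schrecker \cite{GHJS}:
\begin{quote}
For each $\gamma\in(1,4/3)$ there is a real analytic profile defined for all $y\geq0$. Its density is strictly decreasing, it has exactly one sonic point, and $\rho\to0$, $U/y\to0$ as $y\to\infty$.
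\end{quote}
We call it the \emph{Yahil profile}. For $\gamma$ near $4/3$ we shall see that it is unique and regular.

At $\gamma=1$ its counterpart is the Larson--Penston solution, which is nonlinearly stable under radial perturbations \cite{GHJS2}. We show that this stability fails as $\gamma$ approaches $4/3$, which is the regime of supernova cores. It fails for every regular profile.

\begin{theorem}[Linear instability]\label{thm1}
For every $N$ there is $\gamma_N<4/3$ such that every regular profile with $\gamma_N<\gamma<4/3$ has at least $N$ growing modes.

For the Yahil profile, fix $\eta>0$ and $\sqrt{2/3}<\omega_1<\omega_2$. As $\gamma\uparrow4/3$, the number of modes with $|\Re\mu-\frac16|<\eta$ and $\omega_1<\Im\mu<\omega_2$ is at least
\[
\frac3{7\pi}\Big(\sqrt{\omega_2^2-\tfrac23}-\sqrt{\omega_1^2-\tfrac23}-o(1)\Big)\log\frac1{4-3\gamma}.
\]
\end{theorem}

To state the nonlinear result, take a regular profile and fix $y_*<Y<Y_1$ with $W>c$ on $(y_*,Y_1]$. Let $\Omega_Y\subset\mathbb R^3$ be the ball of radius $Y$ and put $\bar\cV=(2nc,U)$. For a solution of \eqref{ep} and a time $T$, define
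\[
\cV(s,y)=\tau^{\gamma-1}\big(2n\sqrt{P'(\varrho)},\,u\big)(t,\tau^{2-\gamma}y),\qquad s=\log(T/\tau).
\]
Let $\cV_0$ be smooth radial data for $(2n\sqrt{P'(\varrho)},u)$ on $\overline{\Omega}_{Y_1}$. We call them $(k,\eta)$-\emph{trapped} if the following two conditions hold.
\begin{itemize}
\item $\|\cV_0-\bar\cV\|_{H^{k+1}(\Omega_{Y_1})}\le\eta$.
\item For some $T$ with $|T-1|\le\eta$, the data have a smooth solution in $\{0\le t<T,\ y\le Y\}$, and $\|\cV(s)-\bar\cV\|_{C^1(\Omega_Y)}\le\eta$ for all $s\ge0$.
\end{itemize}

\begin{theorem}[Nonlinear instability]\label{thm2}
A regular profile has a finite number $N$ of growing modes. There are $k$, $\eta>0$ and an $N$-dimensional space $E$ of smooth radial data such that each translate of $E$ contains at most one $(k,\eta)$-trapped datum.
\end{theorem}

Thus, near $\gamma=4/3$, the data whose solutions stay close to a self-similar collapse have arbitrarily large codimension, even when the collapse time is adjusted. The theorem does not involve the gas outside the ball. It therefore applies to the core of any radial star, whatever its envelope and its vacuum boundary.

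The instability also produces a new kind of singularity.

\begin{theorem}[Discretely self-similar collapse]\label{thm3}
Let $k\ge1$ and $\gamma_1<4/3$. There are $\gamma\in(\gamma_1,4/3)$, $\sT>0$ and a radial $C^k$ solution of \eqref{ep} on $\{t\le0\}\setminus\{(0,0)\}$, with $\varrho>0$, such that
\[
\varrho=|t|^{-2}\tilde\rho\big(\log|t|,\,r/|t|^{2-\gamma}\big),\qquad
u=|t|^{1-\gamma}\tilde U\big(\log|t|,\,r/|t|^{2-\gamma}\big).
\]
The functions $\tilde\rho,\tilde U$ are $\sT$-periodic in their first argument, and $t^2\varrho(t,0)$ is not constant.
\end{theorem}

\begin{remark}
The numbers $\gamma_N$ are not explicit, so the theorems do not decide stability at a given value such as $\gamma=1.3$. We do not determine the fate of the solutions that leave the profile. The solutions of Theorem \ref{thm3} are small oscillations about the Yahil profile, and we do not claim that they are stable.
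\end{remark}

The proofs have three parts. Firstly, we find all limits of profiles as $\gamma\uparrow4/3$. Either the sonic point escapes to infinity, or the profile converges to the limiting homologous core of Goldreich and Weber \cite{GW}. The first case gives many real growing modes. In the second case the sound speed vanishes linearly at the edge of the core, rather than like the square root of the distance as at a physical vacuum. Gas leaves the core through a thin transonic layer, and sound needs a time of order $|\log(4-3\gamma)|$ to reach this layer.

Secondly, we reduce the equation for the Lagrangian displacement to a Schr\"odinger equation on a half-line. Goldreich and Weber observed that compression amplifies sound waves like $\tau^{-1/6}$. The waves can escape through the sonic point, but the layer reflects part of them, and over the long return trip the amplification wins. In spectral terms, the potential has a long plateau and its resonances approach the real frequency axis. This is an instance of the accumulation of eigenvalues on long domains studied in \cite{SS}. The main point is that the reflection coefficient of the layer does not vanish identically.

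Lastly, for Theorem \ref{thm3} we need a simple mode that crosses the imaginary axis and has no resonant harmonic. We find crossings at high frequency, where the reflection coefficient is exponentially small and has no known formula. We select suitable frequencies by a maximum term argument of Wiman--Valiron type \cite{Hay}. A degree argument, as in the topological approach to Hopf bifurcation \cite{AY}, then gives periodic solutions.

We now recall some related work. The physical vacuum problem without gravity was solved in \cite{CS,JM}. Instability of static stars is treated in \cite{J,LW}. Collapsing solutions of \eqref{ep} include the homologous stars at $\gamma=4/3$ \cite{GW}, the dust-like solutions of \cite{GHJ1}, the self-similar solutions of \cite{GHJ2,GHJS}, and the white dwarfs of Chen and Lin \cite{CL}. The astrophysical studies \cite{HM,Lai} found growing modes of the Yahil profile which break spherical symmetry. We know of no earlier radial instability of this profile, and of no earlier discretely self-similar solution of \eqref{ep}. In general relativity, discrete self-similarity was discovered for the scalar field by Choptuik \cite{Cho} and established by Reiterer and Trubowitz \cite{RT}. For implosions without gravity see \cite{MRRS,CSV}. The idea of gaining damping from many derivatives in similarity variables is familiar from \cite{MRRS,GHJS2}.

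The paper has the following plan. Section \ref{s2} derives the equations and Section \ref{s3} fixes notation. Section \ref{s4} treats two limit problems, and Section \ref{s5} describes the profiles near $\gamma=4/3$. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{s6} and \ref{s7}. Section \ref{s8} finds the crossing modes, and Section \ref{s9} proves Theorem \ref{thm3}.

\section{Self-similar and Lagrangian formulation}\label{s2}
In this section we write down the equations for a profile and for its modes.

\subsection{The equations for the profile}
Put
\begin{gather*}
\delta=4-3\gamma,\qquad b=(\gamma-1)(2-\gamma),\qquad h=\rho^{1/n}=nc^2,\qquad M=W/c,\\
m=\int_0^y\rho\,y'^2dy',\qquad g=m/y^2,\qquad G=g-by,\qquad B=h+\tfrac12W^2 .
\end{gather*}
We substitute \eqref{ss} in \eqref{ep} and integrate the continuity equation once. This gives
\begin{equation}\label{prof}
y^2\rho W=\delta m,\qquad m'=y^2\rho,\qquad B'=(3-2\gamma)W-G .
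\end{equation}
Eliminating $W'$, we get
\begin{equation}\label{hprime}
(1-M^2)h'=\frac{2W^2}y+\frac Wn-G .
\end{equation}
Since $\rho=n^nc^{2n}$, we also have
\begin{equation}\label{small}
W^{2n+1}\le n^{-n}\delta g\qquad\text{wherever }0\le W\le c .
\end{equation}

For each $h(0)>0$, Picard iteration in \eqref{hprime} gives a unique \emph{central solution}. It is analytic in $y^2$ and depends smoothly on $h(0)$ and $\gamma$, including $\gamma=4/3$. For every $\gamma$, the constant $\rho=2/3$ is a solution.

The acoustic distance
\[
x=\int_0^y\frac{dy}{c(1-M^2)}
\]
maps $[0,y_*)$ onto $[0,\infty)$. Set
\[
A=\frac cy,\qquad p=\frac Gc,\qquad \lambda=\frac1{2n}\Big(p-\frac Mn-2M^2A\Big).
\]
Then $c_x=-\lambda c$ and $y_x=c(1-M^2)$. The state $\bw=(A,\rho,M,p)$ solves the polynomial system
\begin{equation}\label{auto}
\begin{aligned}
A_x&=-A\big(\lambda+A(1-M^2)\big),& M_x&=(2n+1)\lambda M+(\delta-2MA)(1-M^2),\\
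\rho_x&=-2n\lambda\rho,& p_x&=\lambda p+(1-M^2)(\rho-3b-2pA).
\end{aligned}
\end{equation}
Conversely, \eqref{auto} preserves the relations $\rho=n^nc^{2n}$ and $y^2\rho W=\delta m$, where $m=y^2(pc+by)$. Hence orbits that satisfy them solve \eqref{prof}. Sonic points correspond to the equilibria $\{M=1,\ \lambda=0\}$.

\subsection{The Lagrangian displacement}
Let $(\dot\varrho,\dot u)$ be a radial perturbation of \eqref{ss}. Define the displacement $\xi$ by
\[
r^2\varrho\,\xi=-\int_0^r\dot\varrho\,r'^2dr' .
\]
With $D_t=\partial_t+u\partial_r$, the linearized continuity equation is equivalent to $\dot u=D_t\xi-\xi u_r$. We have $D_t\dot u+u_r\dot u=D_t^2\xi-\xi(D_tu)_r$, so the linearized momentum equation becomes
\[
D_t^2\xi=\big(P'(\varrho)\,r^{-2}(r^2\xi)_r\big)_r+(\varrho^{1/n})_r\,\xi_r+\frac{2\Phi_r}r\,\xi .
\]
Take $\xi=\tau^{2-\gamma-\mu}X(y)$, and put
\begin{gather*}
\mu_c=\frac{7-5\gamma}2=\frac16+\frac56\delta,\qquad \nu=\mu-\mu_c,\\
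\varpi=y^2\rho,\qquad a=c^2-W^2,\qquad Q=\frac{2h'}{ny}+\frac{2g}y-\frac{2c^2}{y^2}.
\end{gather*}
Then $D_t^2$ acts on $X$ as $(\nu+\frac\delta2+W\partial_y)^2-\frac14$. Using $(\varpi W)'=\delta\varpi$, we obtain
\begin{equation}\label{mode}
-\frac1\varpi(\varpi aX')'+2\nu WX'+\Big(\big(\nu+\tfrac\delta2\big)^2-\tfrac14-Q\Big)X=0 .
\end{equation}

\subsection{Reduction to a Schr\"odinger equation}
Let $\varphi=\int_0^yW/a\,dy$ and $\psi=\sqrt{\varpi c}\,e^{-\nu\varphi}X$. The identity $(\varpi W)'=\delta\varpi$ removes the terms linear in $\nu$, and \eqref{mode} turns into
\begin{equation}\label{schr}
-\psi_{xx}+V\psi=-\nu^2\psi,\qquad
V=\frac{(\sqrt{\varpi c})_{xx}}{\sqrt{\varpi c}}+(1-M^2)\Big(\frac{\delta^2-1}4-Q\Big).
\end{equation}
With $w=A(1-M^2)-(n+\frac12)\lambda$, this reads
\begin{equation}\label{Vpoly}
V=w_x+w^2+4\lambda A+(1-M^2)\Big(\frac{\delta^2-1}4-2b-2pA+2A^2\Big).
\end{equation}
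So $V$ is a polynomial in $\bw$, and it vanishes at the sonic equilibria. For a regular profile, $V=O(e^{-2\kappa x})$ as $x\to\infty$. Near the center we have $M,p,\lambda=O(x)$ and $A=x^{-1}+O(x)$. Hence $V=2x^{-2}+O(1)$ there.

\begin{lemma}\label{lem:mode}
Let the profile be regular and $\Re\nu>-\kappa$. Let $\psi\ne0$ be a solution of \eqref{schr} that is $O(x^2)$ at $0$. Let $f\neq 0$ be a multiple of the solution $e^{-\nu x}(1+O(e^{-2\kappa x}))$. Suppose both depend holomorphically on $\nu$.

Then $\mu$ is a mode if and only if $\Wr(\psi,f):=\psi f_x-\psi_xf=0$. Every $C^1$ eigenfunction of the linearized equations with exponent $\mu$ is smooth. If the zero of $\Wr(\psi,f)$ is simple, there is no $C^1$ generalized eigenfunction.
\end{lemma}

\begin{proof}
Near the center, $X/y$ solves a radial elliptic equation in $\mathbb R^5$ with smooth coefficients. Its bounded solutions are smooth, form a line, and correspond to $\psi=O(x^2)$.

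Near the sonic point, equation \eqref{mode} has the form
\[
(y-y_*)X''+\big(1+\nu/\kappa+(y-y_*)f_1\big)X'+f_2X=0
\]
with smooth $f_1,f_2$, and $\Re(1+\nu/\kappa)>0$. Integrating from $y_*$ gives a Volterra equation for the solutions with bounded $X'$. These solutions form a line and are smooth across $y_*$. Since $\varphi-x=-\int_0^y(c+W)^{-1}dy$ is smooth, they correspond to $f$. This proves the first two claims.

Let $X^0(\nu)$ and $X^*(\nu)$ be the regular solutions at the two ends, normalized to agree at the mode. A generalized eigenfunction gives a solution $X_1$ of the $\nu$-derivative of \eqref{mode} that is regular at both ends. Then $X_1-\partial_\nu X^0$ and $X_1-\partial_\nu X^*$ are multiples of $X^0$. Hence the $\nu$-derivative of the Wronskian vanishes.
\end{proof}

\section{Notation}\label{s3}
Constants $C$ may change from line to line, and $\asymp$ means comparable up to such constants. In Sections \ref{s4}--\ref{s6} and \ref{s8} they do not depend on $\gamma$ near $4/3$. We write $\omega=\Im\nu$.

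A pair $\cU=(q,v)$ stands for a radial function and a radial vector field on $\Omega_Y$. Its norm in $H^j(\Omega_Y)$ is $\|\cU\|_j$. We use the operators
\[
\cA(q,v)=(\Div v,\partial_yq),\qquad \sigma(q,v)=(v,q),\qquad \mathsf Gq=y^{-2}\int_0^yq\,y'^2dy' .
\]
For a radial function $q$, the field $\mathsf Gq$ is the gradient of the solution of the Dirichlet problem with source $q$. So $\mathsf G$ gains one derivative, and
\begin{equation}\label{ellA}
\|\cU\|_{j+1}\le C(\|\cA\,\cU\|_j+\|\cU\|_j).
\end{equation}

\section{Preliminary}\label{s4}
In this section we study the two problems that appear at $\gamma=4/3$: the core and the transonic layer.

\subsection{The limiting core}
At $\delta=0$, the system \eqref{prof} becomes the Goldreich--Weber equation
\begin{equation}\label{gw}
H''+\frac2yH'+H^3=\frac23,\qquad H'(0)=0 .
\end{equation}
Let $h_F=(2/3)^{1/3}$.

\begin{lemma}\label{lem:core}
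Every nonconstant solution of \eqref{gw} oscillates about $h_F$, and $(H,H')\to(h_F,0)$ as $y\to\infty$.

Exactly one solution $H_*$ is nonnegative on some $[0,R]$, $R>0$, with $H_*(R)=H_*'(R)=0$. It satisfies $H_*'<0$ on $(0,R)$. The solution of
\[
\mathcal L\phi:=\phi''+\frac2y\phi'+3H_*^2\phi=0,\qquad \phi(0)=1,\quad \phi'(0)=0,
\]
satisfies $\phi(R)<0$.
\end{lemma}

\begin{proof}
The function $\chi=y(H-h_F)$ solves $\chi''+(H^2+Hh_F+h_F^2)\chi=0$, so it oscillates. Let $\Psi(H)=\frac14H^4-\frac23H$ and $\mathcal E=\frac12H'^2+\Psi(H)$. Then $\mathcal E'=-2H'^2/y$. If $\mathcal E$ tended to a value above $\Psi(h_F)$, the integral of $H'^2$ over intervals of a fixed length would be bounded below. This contradicts $\int^\infty H'^2/y<\infty$. So $(H,H')\to(h_F,0)$.

Let $H\geq 0$ have a double zero at $R$. Then $\mathcal E>0$ on $[0,R)$. At any critical point in $[0,R)$ we get $\Psi(H)>0$, hence $H>h_F$, so the point is a strict maximum. Therefore $H'<0$ on $(0,R)$.

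The sign of $\phi(R)$ follows from Kwong's comparison method \cite{Kw}. Put $I=y^3(H'^2+2\Psi)+y^2HH'$. It vanishes at $0$ and at $R$, and $I'=y^2(\frac12H^4-\frac{10}3H)$ changes sign once, from $+$ to $-$. So $I>0$ on $(0,R)$. For $\theta(y)=-yH'/H$ we have
\[
y^2H^2\theta'=I+y^3\big(\tfrac12H^4+\tfrac23H\big)>0 .
\]
Thus $\theta$ increases from $0$ to $\infty$. The functions $\chi_t=yH'+tH$ satisfy
\[
\mathcal L\chi_t=2(t-1)H^3+\tfrac23(t+2),\qquad
\big(y^2(\phi\chi_t'-\chi_t\phi')\big)'=y^2\phi\,\mathcal L\chi_t .
\]

Take $t=1$ and integrate up to the point where $\theta=1$. Since $\mathcal L\chi_1=2$, the function $\phi$ must have a first zero $y_1$ before this point. Now take $t=\theta(y_1)<1$. Then $\mathcal L\chi_t$ is increasing and $\int_0^{y_1}y^2\phi\,\mathcal L\chi_t=0$. Hence $\mathcal L\chi_t>0$ on $[y_1,R]$. If $\phi$ had a second zero $y_2\le R$, we would get
\[
0>\int_{y_1}^{y_2}y^2\phi\,\mathcal L\chi_t=-y_2^2\chi_t(y_2)\phi'(y_2)\ge0 .
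\]
So $\phi(R)<0$.

Finally, for $H(0)>h_F$ consider the value of $H$ at its first minimum. This is a smooth function of $H(0)$, with derivative $\phi(R)<0$ at each of its zeros. It is positive when $\Psi(H(0))\le0$. It is negative for large $H(0)$, because the rescaled solution then approaches the Lane--Emden function of index $3$, which changes sign. So it has exactly one zero.
\end{proof}

\subsection{The transonic layer}
At $\delta=0$ the plane $A=\rho=0$ is invariant under \eqref{auto}. With $z$ as the independent variable, the flow on it is
\begin{equation}\label{plane}
M_z=7\lambda M,\qquad p_z=\lambda p-\tfrac23(1-M^2),\qquad \lambda=\tfrac16\big(p-\tfrac M3\big).
\end{equation}
The point $(M,p)=(1,\frac13)$ is a saddle with eigenvalues $(-1\pm\sqrt{57})/6$. We write the negative one as $-2\kappa_0$, and note that $\kappa_0>0.7$. The point $(0,2)$ is an unstable node with eigenvalues $\frac23$ and $\frac73$.

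\begin{lemma}\label{lem:layer}
The branch of the stable manifold of the saddle that lies in $M<1$ tends to $(0,2)$ as $z\to-\infty$, and $M$ increases along it.
\end{lemma}

\begin{proof}
Near the saddle, the branch lies in $\{0<M<1,\ \lambda>0,\ p<3\}$. This set is invariant backward in $z$. Indeed, $M_z>0$ in it, $\lambda_z=-\frac19(1-M^2)<0$ on $\lambda=0$, and $p_z>0$ on $p=3$. On the backward limit set, $M$ is a constant below $1$ and $\lambda M=0$. Since $\lambda\equiv0$ is impossible, $M=0$. On $M=0$ we have $p_z=(p^2-4)/6$, whose only compact invariant set in $[0,3]$ is $\{2\}$.
\end{proof}

Denote this orbit by $\bw_0(z)$, normalized by $M(0)=\frac12$. Let $V_0(z)$ be the value of \eqref{Vpoly} along it. At the node we have $w=-\frac76$, so
\[
V_0(-\infty)=\tfrac{49}{36}-\tfrac14-\tfrac49=\tfrac23 .
\]
The eigenvalues of the node are not resonant, so Poincar\'e's linearization theorem applies. For large negative $z$, the function $V_0-\frac23$ is a convergent series in $e^{z/3}$ that starts with $e^{2z/3}$. For large positive $z$, $V_0$ is a convergent series in $e^{-2\kappa_0z}$ without constant term. In particular, $V_0$ is holomorphic on a strip $|\Im z|\le\theta_0$.

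For $\omega>\sqrt{2/3}$, let $\zeta=\sqrt{\nu^2+2/3}$ with $\Im\zeta>0$. The equation $-\psi''+V_0\psi=-\nu^2\psi$ has the solutions
\[
f_0=e^{-\nu z}\sum_{j\ge0}a_je^{-2\kappa_0jz},\qquad
e_\pm=e^{\pm\zeta z}\sum_{j\ge0}a_j^\pm e^{jz/3},\qquad a_0=a_0^\pm=1 .
\]
The first series converges near $z=+\infty$ and the second near $z=-\infty$. Their recursions have the denominators $4\kappa_0j(\kappa_0j+\nu)$ and $\frac j3(\frac j3\pm2\zeta)$, which do not vanish. We write
\[
f_0=\beta_-e_-+\beta_+e_+ .
\]
The coefficients $\beta_\pm$ are holomorphic in $\nu$. The coefficient $\beta_+$ measures reflection by the layer.

\begin{lemma}\label{lem:beta}
On the imaginary axis, $\beta_-$ does not vanish and the zeros of $\beta_+$ are isolated. Moreover,
\begin{equation}\label{betabound}
|\beta_+(\nu)|\le Ce^{C|\Re\nu|-\theta_0\omega}\qquad\text{for }\omega\ge2 .
\end{equation}
\end{lemma}

\begin{proof}
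For $\nu=i\omega$ the equation is real. Since $\Wr(f_0,\bar f_0)$ is constant, we get $|\zeta|(|\beta_-|^2-|\beta_+|^2)=\omega$. Hence $\beta_-\ne0$.

Now use $\zeta$ as the parameter. The function $\nu=i\sqrt{2/3-\zeta^2}$ is even and holomorphic near the whole imaginary $\zeta$-axis, including $\zeta=0$. The solution $e_+$ is holomorphic there too, and $e_+(-\zeta)=e_-(\zeta)$. So $\mathcal W(\zeta)=\Wr(e_+,f_0)$ is holomorphic near this axis. For $\Im\zeta>0$ we have
\[
\mathcal W(\zeta)=-2\zeta\beta_-,\qquad \mathcal W(-\zeta)=2\zeta\beta_+ .
\]
The first identity shows that $\mathcal W\not\equiv0$. The second then shows that the zeros of $\beta_+$ are isolated.

For $\omega\ge2$ the denominators above are at least $j/C$ in modulus. Hence $|a_j|+|a_j^\pm|\le C^j$ uniformly in $\nu$. We evaluate $2\zeta\beta_+=\Wr(e_-,f_0)$ on the line $\Im z=-\theta_0$. Where the series converge, both solutions carry a factor $O(e^{-\theta_0\omega})$. Across the remaining bounded interval, $|\psi|+|\psi'|/|\nu|$ grows at most by the factor $Ce^{C|\Re\nu|}$. This gives \eqref{betabound}.
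\end{proof}

\section{The profiles near $\gamma=4/3$}\label{s5}
In this section we join the core to the layer, and then classify all profiles.

\subsection{Solutions issuing from a sonic point}
For $y_*$ in a small compact neighborhood of $R$, let $H(\cdot\,;y_*)$ solve the differential equation in \eqref{gw} with $H=H'=0$ at $y_*$. It is strictly decreasing on $[R/2,y_*]$.

\begin{lemma}\label{lem:sonic}
For small $\delta>0$, exactly one solution of \eqref{prof} is smooth near $y_*$, sonic at $y_*$ and subsonic to the left of it. This solution is subsonic on $[R/2,y_*)$. Let $\epsilon=c(y_*)$, and let $z$ be the acoustic distance measured from the point where $M=\frac12$. Then:
\begin{enumerate}
\item[(a)] $\epsilon\asymp\delta^{1/7}$, $\kappa=\kappa_0+O(\epsilon)$ and $z(R/2)=-3\log(1/\epsilon)+O(1)$.
\item[(b)] $|\bw-\bw_0|\le C\epsilon e^{-z/3}$ for $z(R/2)\le z\le0$, and $|V-V_0|\le C\epsilon e^{-z}$ for $z\ge0$.
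\item[(c)] As $\delta\to0$, the values of $(B,m)$ at $R/2$ converge to those of $(H,\frac29y^3-y^2H')$, in $C^1$ as functions of $y_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1. The layer.} By \eqref{prof} and \eqref{hprime}, $\epsilon$ is the unique positive root of
\[
n^n\epsilon^{2n+1}=\delta\big(by_*+\epsilon/n+2\epsilon^2/y_*\big).
\]
Since $n=3+O(\delta)$, we get $\epsilon\asymp\delta^{1/7}$ and $\partial_{y_*}\epsilon=O(\epsilon)$. The sonic state $\bw_*$ is therefore $O(\epsilon)$-close to $(0,0,1,\frac13)$, and $\partial_{y_*}\bw_*=O(\epsilon)$.

Near this point the surface of sonic equilibria is normally hyperbolic, with one stable and one unstable direction. By \cite{Fen}, the orbits that tend to $\bw_*$ as $z\to\infty$ are the two halves of its one-dimensional stable manifold. This curve is analytic and depends smoothly on $(\bw_*,\gamma)$. On the half $M<1$, the state is an analytic function of $e^{-2\kappa z}$, where $-2\kappa$ is the negative eigenvalue.

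The equation $y_z=c(1-M^2)$ shows that $y$ is a regular parameter on the curve and that $\kappa=(W-c)'(y_*)$. This proves existence and uniqueness near $y_*$. Smooth dependence gives $|\bw-\bw_0|\le C_\ell\,\epsilon$ on $z\ge-\ell$, for each fixed $\ell$. Since $V$ vanishes at $\bw_*$ and $2\kappa_0>1$, it also gives the second bound in (b).

\textbf{Step 2. The plateau.} Let $\mathbf n=(M,p-2)$. Near $(0,0,0,2)$ we have
\[
\mathbf n_z=J\mathbf n+O(|\mathbf n|^2+A+\rho+\delta),
\]
where $J$ has the eigenvalues $\frac23$ and $\frac73$. Fix a small $\eta$, and choose $\ell$ so that $|\mathbf n(-\ell)|\le\eta$.

Go backward from $z=-\ell$ as long as $A\le\eta^2$. The equation for $\mathbf n$ contracts in this direction, so $|\mathbf n|\le C\eta$ and $\lambda$ is close to $\frac13$. Thus $A$ grows exponentially, $y$ changes by $O(\eta^2)$, and $\rho\le CA$. Duhamel's formula gives $|\mathbf n|\le C(e^{z/2}+A+\delta)$.

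It follows that $A$ reaches $\eta^2$ after a distance $O(\log(1/\epsilon))$, and that $\lambda-\frac13$ has a bounded integral there. Hence
\begin{equation}\label{csize}
c\asymp A\asymp\epsilon e^{-z/3}.
\end{equation}
The difference between $\mathbf n$ and its value along $\bw_0$ solves a linear equation with matrix $J+O(\eta)$ and source $O(A+\delta)$. This proves the first bound in (b) on this range.

\textbf{Step 3. The core.} By \eqref{small}, $W\to0$ uniformly as long as the flow is subsonic and bounded. Hence
\[
B'=\tfrac29y-m/y^2+o(1),\qquad m'=y^2B^3+o(1),
\]
while $(B,m)(y_*)\to(0,\frac29y_*^3)$. By Gronwall's inequality, $(B,m)$ converges uniformly to $(H,\frac29y^3-y^2H')$.

To the left of the point where $A=\eta^2$, the limit $H$ is bounded below. So $M\to0$ there, and the solution stays subsonic down to $R/2$. This part has bounded acoustic length. We obtain (a), (b) and the $C^0$ part of (c), and \eqref{csize} holds down to $R/2$.

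\textbf{Step 4. The derivative in $y_*$.} Let a dot denote $\partial_{y_*}$ at fixed $y$. At $z=0$, the quantities $c/\epsilon$, $(y-y_*)/\epsilon$, $M$ and $p$ are smooth functions of $(\bw_*,\gamma)$. Also $B'$ and $m'$ are $O(\epsilon)$ there. Therefore
\[
\dot B=O(\epsilon),\qquad \dot m=\tfrac23y_*^2+O(\epsilon)\qquad\text{at }z=0 .
\]
For $z\le0$, differentiation of \eqref{prof} gives
\[
\dot B'=(3-2\gamma)\frac Wa\Big(\frac{c^2\dot m}m-\dot B\Big)-\frac{\dot m}{y^2},\qquad
\dot m'=\frac{y^2\rho}a\Big(\dot B-\frac{W^2\dot m}m\Big).
\]
Here $(W/a)\,dy=M\,dz$. From $Mc^{2n+1}\asymp\delta$ and \eqref{csize} we get $M\le Ce^{2z}$.

Gronwall's inequality now shows that $\dot m$ is bounded and that $|\dot B|\le C(\epsilon+y_*-y)\le Cc$. So the first term of $\dot B'$ has an integral of size $C\int Mc\,dz=O(\epsilon)$. Hence $(\dot B,\dot m)$ converges uniformly to the solution of
\[
\dot B'=-\dot m/y^2,\qquad \dot m'=3y^2H^2\dot B,\qquad (\dot B,\dot m)(y_*)=(0,\tfrac23y_*^2).
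\]
This is the $y_*$-derivative of the limit in Step 3.
\end{proof}

\subsection{The Yahil profile}

\begin{proposition}\label{prop:yahil}
For small $\delta>0$ there is exactly one profile with $(h(0),y_*)$ in a fixed neighborhood of $(H_*(0),R)$. It is regular, it depends continuously on $\gamma$, and $(h(0),y_*)\to(H_*(0),R)$ as $\delta\to0$. The number $\mu=0$ is not a mode.

Let $\Lambda$ be the value of $x$ at which $M=\frac12$, and put $V_1(x)=V(x)-V_0(x-\Lambda)$. Then $\Lambda=\frac37\log(1/\delta)+O(1)$, and
\begin{equation}\label{V1}
\begin{aligned}
|V-2x^{-2}|&\le C&&\text{on }(0,1],\\
|V_1|+|\partial_xV_1|&\le Ce^{-x/3}&&\text{on }[1,\Lambda],\\
|V_1|&\le Ce^{-\Lambda/3}e^{-(x-\Lambda)}&&\text{on }[\Lambda,\infty).
\end{aligned}
\end{equation}
As $\delta\to0$, $V$ converges locally uniformly on $(0,\infty)$ to a real function $V_c$ with $V_c-\frac23=O(e^{-x/3})$ at infinity.
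\end{proposition}

\begin{proof}
We match the values of $(B,m)$ at $R/2$ for the central solution and for the solution of Lemma \ref{lem:sonic}. The mismatch is a function of $(h(0),y_*)$. It converges in $C^1$ to the mismatch for \eqref{gw}, which vanishes at $(H_*(0),R)$.

The columns of the limiting Jacobian come from two nonzero solutions of $\mathcal L\chi=0$. One is $\phi$, and the other vanishes at $R$. They are independent because $\phi(R)\ne0$. The implicit function theorem gives the profile and its continuity.

For $\delta>0$ the two columns remain independent. They give solutions of \eqref{mode} with $\mu=0$, one regular at $0$ and the other at $y_*$. By Lemma \ref{lem:mode}, $\mu=0$ is not a mode.

Finally, $V$ and $V_x$ are polynomials in $\bw$. So \eqref{V1} follows from Lemma \ref{lem:sonic} and $\epsilon\asymp e^{-\Lambda/3}$. The convergence of $V$ follows from that of the central solution.
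\end{proof}

\begin{proposition}\label{prop:dich}
Take any sequence of profiles with $\gamma\uparrow4/3$. After passing to a subsequence, one of the following holds.
\begin{enumerate}
\item[(I)] They are the profiles of Proposition \ref{prop:yahil}.
\item[(II)] $y_*\to\infty$, and $h$ converges locally uniformly to a solution of \eqref{gw}.
\end{enumerate}
Profiles with strictly decreasing density fall under (I). In particular, for $\gamma$ near $4/3$ the Yahil profile is unique and is the one in Proposition \ref{prop:yahil}.
\end{proposition}

\begin{proof}
Suppose first that $h(0)$ is bounded. Since $B'\le C\sqrt B+by$, the functions $B$ and $g$ are bounded on bounded parts of $[0,y_*]$. There $B$ is uniformly Lipschitz, and $W\to0$ by \eqref{small}. Along a subsequence, $y_*\to y_\infty\in[0,\infty]$ and $h$ converges to a nonnegative solution $H$ of \eqref{gw}. If $y_\infty=\infty$, we are in case (II).

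Let $y_\infty<\infty$. Then $H(y_\infty)=0$, because $c=W$ at $y_*$. Also, \eqref{hprime} gives
\[
G(y_*)=2W^2/y_*+W/n>0 .
\]
So the mean density inside $y_*$ exceeds $3b$, which excludes $y_\infty=0$. Then $G(y_*)\to0$, that is, $H'(y_\infty)=0$. By Lemma \ref{lem:core}, $H=H_*$ and $y_\infty=R$. This is case (I).

Now suppose $h(0)\to\infty$. Divide $h$ and $W^2$ by $h(0)$, and multiply $y$ by $h(0)^{(n-1)/2}$. The same argument gives a nonnegative solution of $H''+\frac2yH'+H^3=0$ with $H(0)=1$. It either exists and stays nonnegative for all $y$, or ends at a double zero. Both are impossible for the Lane--Emden function of index $3$.

Finally, consider strictly decreasing profiles in case (II). Then $H$ is monotone, so $H\equiv h_F$. Compare with the constant solution $\rho=\frac23$, whose enthalpy is $h_\gamma=(2/3)^{1/n}$. Smooth dependence of the central solution gives, on bounded intervals,
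\[
h'=(h(0)-h_\gamma)\Big(\partial_y\frac{\sin(\sqrt3h_Fy)}{\sqrt3h_Fy}+o(1)\Big),\qquad h(0)\ne h_\gamma .
\]
This changes sign, which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s6}
By Proposition \ref{prop:dich}, it is enough to show that the number of growing modes tends to infinity in each of the two cases.

\subsection{Profiles whose sonic point escapes}
For a regular profile, $-\partial_x^2+V$ is self-adjoint and bounded below on $L^2(0,\infty)$. Its essential spectrum is $[0,\infty)$ and its eigenvalues are simple. By Lemma \ref{lem:mode}, each eigenvalue $-\nu^2$ with $\nu>0$ gives a mode $\mu=\mu_c+\nu>0$. For $\psi=\sqrt{\varpi c}\,\chi$, the quadratic form is
\[
\int\varpi\Big(a\chi'^2+\Big(\frac{\delta^2-1}4-Q\Big)\chi^2\Big)dy .
\]

Fix $N$ and a large $\ell$. In case (II), equation \eqref{hprime} shows that $h\to H$ in $C^1[\ell,2\ell]$, and $g\to\frac29y-H'$. By Lemma \ref{lem:core}, $Q$ is close to $\frac49$ on this interval. Also $a\le1$ and $\varpi\asymp\ell^2$ there.

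Take $N+1$ bumps of width $\ell/(N+1)$ with disjoint supports. For large $\ell$, the form is negative on their span. This gives $N+1$ positive modes, at most one of which equals $1$.

\subsection{The Yahil profile}
Let $\psi$ be the solution of \eqref{schr} with $\psi\sim\frac23\nu^2x^2$ at $0$. Put
\[
F(x)=e^{-\zeta\Lambda}f_0(x-\Lambda),\qquad \cQ=\beta_+e^{-2\zeta\Lambda}.
\]
Let $f$ be the solution in Lemma \ref{lem:mode} that is asymptotic to $F$. We have $\Wr(\psi,F)_x=-V_1\psi F$. Hence, for $|\Re\nu|\le\frac15$ and any $x_0\ge1$,
\begin{equation}\label{wr}
\Wr(\psi,f)=\Wr(\psi,F)(x_0)-\int_{x_0}^\infty V_1\psi F\,dx .
\end{equation}

Let $I\subset(0,\infty)$ be a compact interval such that $\beta_+\ne0$ for $\zeta\in iI$. Consider $\zeta=i\varkappa+O(1/\Lambda)$ with $\varkappa\in I$. By \eqref{V1} and the decay of $V_0$,
\begin{equation}\label{L1}
\int_1^\Lambda|V-\tfrac23|\,dx+\int_\Lambda^\infty|V|\,dx\le C .
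\end{equation}
Variation of constants shows that $\psi$ and $F$ are bounded on $[1,\Lambda]$, and are $O(e^{C(x-\Lambda)/\Lambda})$ afterwards. So the integral in \eqref{wr} is $O(e^{-x_0/3})$.

At a fixed $x_0$, the solution $\psi$ converges to the regular solution for the potential $V_c$ with $\zeta=i\varkappa$. That solution is real and nonzero. As $x\to\infty$ it therefore equals $\alpha e^{i\varkappa x}+\bar\alpha e^{-i\varkappa x}+o(1)$, where $\alpha(\varkappa)\ne0$ is continuous. Also $F=\beta_-e^{-\zeta x}+\cQ e^{\zeta x}+o(1)$ near $x_0$.

Letting $\delta\to0$ and then $x_0\to\infty$, we obtain, uniformly in $\varkappa$,
\[
\Wr(\psi,f)=-2i\varkappa\,\alpha\beta_-\big(1-\Theta(\varkappa)e^{-2\zeta\Lambda}\big)+o(1),\qquad
\Theta=\frac{\bar\alpha\beta_+}{\alpha\beta_-}.
\]
Here $\beta_\pm$ are evaluated at $\zeta=i\varkappa$. The function $\Theta$ is continuous and nonzero on $I$.

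There are at least $|I|\Lambda/\pi-O(1)$ points $\varkappa_l\in I$ with $2\varkappa_l\Lambda-\arg\Theta(\varkappa_l)\in2\pi\mathbb Z$ whose mutual distances are at least $(\pi-o(1))/\Lambda$. By Rouch\'e's theorem, each gives a zero of the Wronskian at
\[
\zeta=i\varkappa_l+\frac{\log|\Theta(\varkappa_l)|+o(1)}{2\Lambda}.
\]
These zeros are distinct. The corresponding modes satisfy
\[
\mu=\tfrac16+i\sqrt{\tfrac23+\varkappa_l^2}+O(1/\Lambda).
\]
By Lemma \ref{lem:beta}, finitely many intervals $I$ cover any bounded range of $\varkappa$ up to arbitrarily small length. Since $\Lambda=\frac37\log(1/\delta)+O(1)$, the theorem follows.\qed

\section{Higher-order energy estimates and proof of Theorem \ref{thm2}}\label{s7}
In this section the profile is fixed and regular. Constants may depend on it. They are uniform over compact families of profiles.

\subsection{The equation for a perturbation}
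In similarity variables, \eqref{ep} is the symmetric hyperbolic system
\[
\partial_s\cV+(\gamma-1)\cV+\big((2-\gamma)y+\cV_2\big)\partial_y\cV+\frac{\cV_1}{2n}\cA\cV+\Big(0,\mathsf G\big(\cV_1^2/4n\big)^n\Big)=0 .
\]
For $\cU=\cV-\bar\cV$ it becomes
\begin{equation}\label{pert}
\partial_s\cU=L\cU+\cB(\cU)\cU,\qquad L=-W\partial_y-c\cA+L_0 .
\end{equation}
Here $L_0$ is a smooth multiplication operator plus the gravitational term, which gains a derivative. The operator $\cB(\cZ)$ has the form
\begin{equation}\label{Bform}
\cB=-\tilde W\partial_y-\tilde c\,\cA+\tilde L_0 ,
\end{equation}
where $(\tilde c,\tilde W)=(\cZ_1/2n,\cZ_2)$ and $\tilde L_0$ is the gravitational remainder.

We say that an operator \eqref{Bform} has \emph{size $\eta$} if $\|(\tilde c,\tilde W)\|_k\le\eta$ and $\tilde L_0$ has norm at most $\eta$ on $H^j$ for $j\le k$. We always take $k\geq5$.

Since $W>c$ at $y=Y$, all characteristics leave $\Omega_Y$, and no boundary condition is needed. Extending the coefficients to $\mathbb R^3$, the linear theory of symmetric hyperbolic systems \cite{Kato} solves $\partial_s\cU=(L+\cB(s))\cU$ in $H^j$, $j\le k$, for $\cB$ of small size. We write $S(s)=e^{sL}$.

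\subsection{A commuting operator}
We write $\equiv$ for equality modulo operators that are bounded on every $H^j$.

\begin{lemma}\label{lem:P}
There are a smooth even function $a_1$ and a smooth odd function $a_2$ such that $\cP=a_1L+a_2\partial_y$ satisfies $[\cP,L]\equiv-\kappa\cP$ and
\begin{equation}\label{ellP}
\|\cU\|_k\le C(\|\cP^k\cU\|_0+\|\cU\|_{k-1}).
\end{equation}
\end{lemma}

\begin{proof}
For a smooth odd function $o$ and a smooth even function $e$, direct computation on radial pairs gives
\[
o\,\partial_y\equiv o\,\sigma\cA,\qquad [\cA,o\,\partial_y]\equiv o'\cA,\qquad [\cA,e]=e'\sigma .
\]
We identify the matrix $e+o\sigma$ with the function $e+o$ on $[-Y,Y]$. This identification respects products.

Extend $c$ evenly and $W$ oddly. Put $l=c+W$ and $\mathsf p=a_1l-a_2$. Then $L\equiv-l\cA$ and $\cP\equiv-\mathsf p\cA$. Moreover,
\[
[\cP,L]=[a_1,L]L+[a_2\partial_y,L]\equiv(-a_1'l^2+a_2'l-a_2l')\cA=(l'\mathsf p-l\mathsf p')\cA .
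\]

The function $l$ vanishes only at $-y_*$, and $l'(-y_*)=\kappa$. So
\[
\mathsf p=\exp\int_0^y\frac{l'-\kappa}l\,dy
\]
is smooth and positive, and it satisfies $l'\mathsf p-l\mathsf p'=\kappa\mathsf p$. The even and odd parts of $\mathsf p$ determine $a_1$ and $a_2$. This proves the commutation relation. Since the matrix $\mathsf p$ is invertible, \eqref{ellP} follows from \eqref{ellA}.
\end{proof}

\begin{lemma}\label{lem:energy}
For each large $k$ there is $\eta>0$ with the following property. If $\cB(s)$ has size $\eta$ and $\partial_s\cU=(L+\cB)\cU$, then
\begin{equation}\label{energy}
\frac d{ds}\|\cP^k\cU\|_0\le-\|\cP^k\cU\|_0+C\|\cU\|_{k-1}.
\end{equation}
For smooth solutions of \eqref{pert}, the same estimate holds if $\|\cU\|_{C^1}\le\eta$.
\end{lemma}

\begin{proof}
Let $\cB_1=-\tilde W\partial_y-\tilde c\,\cA$. Integration by parts gives
\[
\Re\langle(L+\cB_1)\cU,\cU\rangle_{L^2}\le C_0\|\cU\|_0^2,
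\]
with $C_0$ independent of $k$. The boundary term has a good sign because $W>c$ at $Y$.

By Lemma \ref{lem:P}, $\cP^kL-(L-k\kappa)\cP^k$ maps $H^{k-1}$ to $L^2$. The principal parts of $\cP$ and $\cB_1$ are sums of a scalar vector field and a scalar multiple of $\cA$, so their symbols commute. The Moser inequalities then bound $[\cP^k,\cB_1]\cU$ and $\cP^k\tilde L_0\cU$ in $L^2$ by $C\eta\|\cU\|_k$. For $\cB=\cB(\cU)$ they give the bound $C\|\cU\|_{C^1}\|\cU\|_k$. Thus
\[
\frac d{ds}\|\cP^k\cU\|_0\le(C_0-k\kappa)\|\cP^k\cU\|_0+C\|\cU\|_{k-1}+C\eta\|\cU\|_k .
\]
Take $k\kappa\ge C_0+2$, use \eqref{ellP}, and choose $\eta$ small.
\end{proof}

Let $\mathcal S$ be the evolution operator of such a linear equation over a time $\sT>0$. By \eqref{energy},
\[
\|\cP^k\mathcal S\cU\|_0\le e^{-\sT}\|\cP^k\cU\|_0+C\|\cU\|_{k-1}.
\]
Hence, for $|Z|>e^{-\sT}$,
\begin{equation}\label{fred}
\|\cU\|_k\le C_Z\big(\|(Z-\mathcal S)\cU\|_k+\|\cU\|_{k-1}\big).
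\end{equation}
So $Z-\mathcal S$ is semi-Fredholm in this region. It is invertible for large $Z$, and therefore Fredholm of index zero. In particular, the spectrum of $S(1)$ in $|Z|>e^{-1}$ consists of isolated eigenvalues of finite multiplicity.

\subsection{Proof of Theorem \ref{thm2}}
Choose $k$ so that Lemma \ref{lem:energy} holds for $k-1$, $k$ and $k+1$. Let $\Pi$ be the spectral projection of $S(1)$ on $H^{k-1}$ for $|Z|>1$. It has finite rank. For some $\theta>0$ and all $s\ge0$,
\[
\|S(s)(1-\Pi)\|\le Ce^{\theta s},\qquad \|S(-s)\Pi\|\le Ce^{-2\theta s}.
\]

The eigenfunctions of the growing modes extend smoothly to $\overline\Omega_{Y_1}$, because \eqref{mode} is nonsingular beyond $y_*$. They lie in the range of $\Pi$, so there are finitely many growing modes. Let $E$ be the span of their real and imaginary parts. The range of $\Pi$ also contains
\[
\phi_1=(\gamma-1)\bar\cV+(2-\gamma)y\partial_y\bar\cV,
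\]
the eigenfunction for $\mu=1$. It does not belong to $E$.

Take two trapped data whose difference $e$ lies in $E$. Let $T_1,T_2$ be their collapse times and $\cU_1,\cU_2$ the corresponding solutions of \eqref{pert}. Apply \eqref{energy} at order $k+1$ and interpolate $H^k$ between $H^{k+1}$ and $L^2$. This gives $\|\cU_i(s)\|_{k+1}\le C\eta$ for all $s$. Hence $\cU=\cU_1-\cU_2$ solves $\partial_s\cU=(L+\cB)\cU$ with $\cB$ of size $C\eta$.

Put $N_j=\sup_{s\geq0}e^{-3\theta s/2}\|\cU(s)\|_j$, which is finite for $j\le k$. Since $\cU$ is bounded,
\[
\Pi\cU(s)=-\int_s^\infty S(s-s')\Pi\cB\cU(s')\,ds' .
\]
For $(1-\Pi)\cU$ we use Duhamel's formula from $s=0$. Since $\|\cB\cU\|_{k-1}\le C\eta\|\cU\|_k$, we obtain
\[
N_{k-1}\le C\|\cU(0)\|_k+C\eta N_k,\qquad \|\Pi\cU(0)\|_{k-1}\le C\eta N_k .
\]
On the other hand, \eqref{energy} gives $N_k\le C\|\cU(0)\|_k+CN_{k-1}$. For small $\eta$ we conclude that
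\begin{equation}\label{cone}
\|\Pi\cU(0)\|_{k-1}\le C\eta\|\cU(0)\|_k .
\end{equation}

Data $\cV_0$ with collapse time $T$ correspond to $\cV(0,y)=T^{\gamma-1}\cV_0(T^{2-\gamma}y)$. Therefore, in $H^k$,
\[
\cU(0)=e+(T_1-T_2)\phi_1+O\big(\eta(|e|+|T_1-T_2|)\big),
\]
where $|\cdot|$ is any norm on $E$. Inserting this in \eqref{cone} gives
\[
|e|+|T_1-T_2|\le C\eta(|e|+|T_1-T_2|).
\]
So $e=0$ if $\eta$ is small.\qed

\section{Modes crossing the imaginary axis}\label{s8}
In this section we return to the Yahil profile and the notation of Section \ref{s6}. The imaginary $\mu$-axis is the line $\Re\nu=-\frac16+O(\delta)$, and $\delta\asymp e^{-7\Lambda/3}$.

\subsection{The Wronskian at high frequency}

\begin{lemma}\label{lem:hf}
If $|\Re\nu+\frac16|\le2/\Lambda$ and $\omega^2\ge\Lambda$, then
\[
D(\nu):=\frac{\Wr(\psi,f)}{-2\nu}=1-\cQ+O\Big((1+|\cQ|)\Big(\frac1\omega+\frac\Lambda{\omega^2}\Big)\Big).
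\]
\end{lemma}

\begin{proof}
We have $\zeta=\nu+O(1/\omega)$ and $\Re\zeta=-\frac16+O(1/\Lambda)$. The Volterra equations give
\[
e_\pm=e^{\pm\zeta z}(1+O(1/\omega))\quad(z\le0),\qquad f_0=e^{-\nu z}(1+O(1/\omega))\quad(z\ge0),
\]
with the corresponding formulas for first derivatives. They converge because the decay rates of $V_0-\frac23$ and $V_0$ exceed $2|\Re\zeta|$ and $2|\Re\nu|$. Hence $\beta_-=1+O(1/\omega)$. On $[1,\Lambda]$ we get
\[
|F|\le C(e^{x/6}+|\cQ|e^{-x/6}),\qquad |F_x+\zeta F|\le C(e^{x/6}+\omega|\cQ|e^{-x/6}).
\]

On $(0,1]$ we compare $\psi$ with $2\big(\cosh\nu x-\frac{\sinh\nu x}{\nu x}\big)$, the regular solution for the potential $2x^{-2}$. By \eqref{V1}, at $x=1$ we have
\[
\psi=2\cosh\nu+O(1/\omega),\qquad \psi_x=2\nu\sinh\nu+O(1).
\]
Therefore
\[
\Wr(\psi,F)(1)=-2\nu(1-\cQ)+O(1+|\cQ|).
\]

By \eqref{L1}, $|\psi|\le Ce^{x/6}$ on $[1,\Lambda]$. The function $\psi_1=\psi_x+\zeta\psi$ solves $\partial_x\psi_1=\zeta\psi_1+(V-\frac23)\psi$. Hence $|\psi_1|\le C(e^{x/6}+\omega e^{-x/6})$. Now write
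\[
2\zeta\psi F=-(\psi F)_x+\psi_1F+\psi(F_x+\zeta F)
\]
and integrate by parts. With \eqref{V1} this gives
\[
\Big|\int_1^\Lambda V_1\psi F\,dx\Big|\le\frac C\omega(1+|\cQ|)\Big(1+\int_1^\Lambda e^{-x/3}(\omega+e^{x/3})\,dx\Big)\le C(1+|\cQ|)\Big(1+\frac\Lambda\omega\Big).
\]
For $x\ge\Lambda$ we have $|\psi F|\le Ce^{\Lambda/3}e^{(x-\Lambda)/2}$, so the rest of the integral is $O(1)$. The lemma follows from \eqref{wr} with $x_0=1$.
\end{proof}

\subsection{The choice of frequencies}

\begin{lemma}\label{lem:good}
There are arbitrarily large $\omega_0$ such that, with $\nu_0=-\frac16+i\omega_0$ and $\sL=\log\omega_0$, the following hold.
\begin{enumerate}
\item[(a)] $\omega_0/C\le\log(1/|\beta_+(\nu_0)|)\le C\omega_0\sL^2$.
\item[(b)] For $|\nu-\nu_0|\le1/(C\sL)$,
\[
\log\frac{\beta_+(\nu)}{\beta_+(\nu_0)}=b_1(\nu-\nu_0)+O(\sL^2|\nu-\nu_0|^2),\qquad |b_1|\le C\sL,\quad \Im b_1\ge0 .
\]
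\item[(c)] $|\beta_+(\nu)|=o(|\beta_+(\nu_0)|)$ as $\omega_0\to\infty$, uniformly for $\omega\ge\frac32\omega_0$ and $|\Re\nu+\frac16|\le1/\sL$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi(Z)=\beta_+(-\frac16+iZ)$ for $\Re Z\ge2$. By Lemma \ref{lem:beta}, $\chi\not\equiv0$ and
\[
|\chi(Z)|\le Ce^{C|\Im Z|-\theta_0\Re Z}.
\]

For a large constant $C_1$, the function $\chi(Z)e^{C_1Z\log Z}$ decays exponentially along $\Re Z=2$. Suppose it were bounded on the real axis. The Phragm\'en--Lindel\"of principle in the two quadrants would make it bounded in the half-plane. A bounded holomorphic function with exponentially decaying boundary values vanishes identically, which is excluded. So there are arbitrarily large real $\omega'$ with
\[
|\chi(\omega')|\ge e^{-C_1\omega'\log\omega'} .
\]

Let $K=\lceil2C_1\omega'\log\omega'\rceil$. Let $\omega_0$ maximize $Z^K|\chi(Z)|$ on $[2,\infty)$, and call the maximum $\mathfr{M}$. Then $\mathfrak M\ge(\omega'/2)^K$. The upper bound on $\chi$ gives
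\[
\omega_0\ge\omega'/3,\qquad \theta_0\omega_0\le K\log(2\omega_0/\omega')+C .
\]
Hence $\omega_0\le\omega'\log^2\omega'$. Since $\log(1/|\chi(\omega_0)|)\le K\log(2\omega_0/\omega')$, part (a) follows.

On $\Re Z=2$ we have $|Z|^K\le(\omega'/2)^Ke^{2K|\Im Z|/\omega'}$, and $K/\omega'\le C\sL$. Applying the Phragm\'en--Lindel\"of principle in each quadrant again, we get
\[
|\chi(Z)|\le C|\chi(\omega_0)|\,\Big(\frac{\omega_0}{|Z|}\Big)^Ke^{C\sL|\Im Z|}.
\]
This proves (c). It also shows that $|\chi|\le C|\chi(\omega_0)|$ on the disc $|Z-\omega_0|\le1/\sL$. Cauchy's estimates then give the expansion in (b). Finally, $b_1=-i(\log\chi)'(\omega_0)$, and the maximum condition gives $\Im b_1=K/\omega_0>0$.
\end{proof}

\begin{proposition}\label{prop:cross}
There are intervals $[\gamma_-,\gamma_+]$ arbitrarily close to $4/3$, a continuous family of modes $\mu(\gamma)$ of the Yahil profile on each of them, and $\varsigma_0\in(0,1)$, such that:
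\begin{enumerate}
\item[(a)] $\Im\mu>0$ and $\Re\mu(\gamma_-)<0<\Re\mu(\gamma_+)$.
\item[(b)] $\mu(\gamma)$ is an algebraically simple eigenvalue of $L$.
\item[(c)] If $|\varsigma|\le\varsigma_0$ and $\sT=(2\pi+\varsigma)/\Im\mu(\gamma)$, then $L$ has no eigenvalue in $\frac{2\pi i}\sT\mathbb Z$, except possibly $\mu$ and $\bar\mu$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a large $\omega_0$ from Lemma \ref{lem:good}, and let $\zeta_0=\zeta(\nu_0)$. Define $\Lambda_0>0$ and $|\vartheta|\le\pi$ by
\[
\beta_+(\nu_0)e^{-2\zeta_0\Lambda_0}=e^{i\vartheta}.
\]
Then $\omega_0/C\le\Lambda_0\le C\omega_0\sL^2$.

The length $\Lambda$ is continuous in $\gamma$ and tends to infinity. So there is an interval $[\gamma_-,\gamma_+]$ on which $d=\Lambda-\Lambda_0$ runs from $-\omega_0^{-1/2}$ to $\omega_0^{-1/2}$ and stays between these values.

For $|\nu-\nu_0|\le C\omega_0^{-1/2}$, Lemma \ref{lem:good}(b) and $\zeta'=1+O(\omega^{-2})$ give
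\[
\log\cQ=-(2\Lambda-b_1)(\nu-\nu_1)+O(\sL^2/\omega_0),\qquad
\nu_1=\nu_0+\frac{i\vartheta-2\zeta_0d}{2\Lambda-b_1}.
\]
Note that $|\nu_1-\nu_0|\le C\omega_0^{-1/2}$. Taking real parts,
\[
\Re\nu_1+\frac16=\frac d\Lambda\Big(\frac16+o(1)+(1+o(1))\frac{\omega_0\Im b_1}{2\Lambda}\Big)+O\Big(\frac\sL{\Lambda^2}\Big).
\]
The bracket lies between $\frac17$ and $C\sL$. In particular, $\Re\nu_1+\frac16=o(1/\Lambda)$. On the disc $|\nu-\nu_1|\le1/\Lambda$, Lemma \ref{lem:hf} therefore yields
\[
D=1-e^{-(2\Lambda-b_1)(\nu-\nu_1)}+O(\sL^2/\omega_0).
\]

By Rouch\'e's theorem, $D$ has exactly one zero in this disc, and it is simple. It depends continuously on $\gamma$ and equals $\nu_1+O(\sL^2/(\omega_0\Lambda))$. At the endpoints of the interval, this error and $\delta$ are much smaller than $|d|/\Lambda$. This proves (a), and Lemma \ref{lem:mode} gives (b).

It remains to test the points $2\pi ij/\sT$ for $j\ge0$.
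\begin{itemize}
\item The case $j=0$ is excluded by Proposition \ref{prop:yahil}.
\item For $j=1$ and small $\varsigma_0$, the corresponding $\nu$ lies in the disc above. So the point is an eigenvalue only if it equals $\mu$.
\item For $j\ge2$, we use $|\beta_+(\nu_0)|e^{\Lambda/3}\asymp1$ and Lemma \ref{lem:good}(c) to get $\cQ=o(1)$. Then $D=1+o(1)$ by Lemma \ref{lem:hf}.
\end{itemize}
Negative $j$ follow by complex conjugation.
\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{s9}
We first construct a periodic solution of \eqref{pert} on a ball, and then extend it to all of space.

\subsection{Periodic solutions on a ball}
Take $Y=R+1$ and an interval from Proposition \ref{prop:cross} contained in $(\gamma_1,4/3)$. On this interval the Yahil profiles form a compact family in $C^\infty(\overline\Omega_Y)$. Fix a Sobolev index $k$ as large as we like, so that Lemma \ref{lem:energy} holds for the whole family.

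Let $\phi_\gamma$ be the eigenfunction for $\mu(\gamma)$, normalized so that its first component equals $1$ at $y=0$. This is possible because $X'(0)\ne0$. Let $E_\gamma$ be the span of $\Re\phi_\gamma$ and $\Im\phi_\gamma$, and let $E_\gamma^\perp$ be its $L^2$-orthogonal complement in $H^k$.

The parameters $(\gamma,\varsigma)$ range over the rectangle $[\gamma_-,\gamma_+]\times[-\varsigma_0,\varsigma_0]$, and $\sT$ is as in Proposition \ref{prop:cross}. Let $\cZ$ be small in $L^\infty(0,\sT;H^k)$ and Lipschitz in time with values in $H^{k-1}$. We write $\mathcal S_\cZ$ for the evolution operator of $L+\cB(\cZ)$ over $[0,\sT]$.

\begin{lemma}\label{lem:border}
For small $\cZ$, the map
\[
(w,\Xi)\mapsto(1-\mathcal S_\cZ)w+\Re(\Xi\phi_\gamma)
\]
is an isomorphism from $E_\gamma^\perp\times\mathbb C$ onto $H^k$. Its inverse is bounded uniformly in $\cZ$ and in the parameters.
\end{lemma}

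\begin{proof}
By \eqref{fred}, the map is Fredholm of index zero.

Let $\cZ=0$ and let $(w,\Xi)$ be in the kernel. Then $S(s)w$ is $\sT$-periodic in the quotient $H^k/E_\gamma$. A nonzero Fourier coefficient would be an eigenvector of $L$ on this quotient, with eigenvalue in $\frac{2\pi i}\sT\mathbb Z$. Proposition \ref{prop:cross}(b) and (c) exclude this. So $w\in E_\gamma$, and hence $w=0$ and $\Xi=0$.

Suppose the uniform bound fails. Then there are $\cZ_j\to0$, convergent parameters, and unit vectors $(w_j,\Xi_j)$ whose images tend to zero. By \eqref{fred}, $\|w_j\|_{k-1}+|\Xi_j|$ is bounded below. A subsequence converges in $H^{k-1}\times\mathbb C$ to a nonzero element of the kernel at $\cZ=0$, which is a contradiction.
\end{proof}

Fix a small amplitude $\alpha>0$. Given $(\cZ,\gamma,\varsigma)$, we look for $\cU$ and $\Xi$ with
\[
\partial_s\cU=(L+\cB(\cZ))\cU,\qquad \cU(0)-\alpha\Re\phi_\gamma\in E_\gamma^\perp,\qquad \cU(\sT)-\cU(0)=\alpha\Re(\Xi\phi_\gamma).
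\]
With $w=\cU(0)-\alpha\Re\phi_\gamma$, these conditions read
\[
(1-\mathcal S_\cZ)w+\alpha\Re\big((1+\Xi-e^{\mu\sT})\phi_\gamma\big)=\alpha(\mathcal S_\cZ-\mathcal S_0)\Re\phi_\gamma .
\]
Since $\phi_\gamma$ is smooth, the right side is $O(\alpha\|\cZ\|_{L^\infty H^k})$ in $H^k$. Lemma \ref{lem:border} gives a unique solution. It satisfies
\[
\|\cU\|_{L^\infty H^k}\le C_1\alpha,\qquad \|\partial_s\cU\|_{L^\infty H^{k-1}}\le C_2\alpha,
\]
with $C_1,C_2$ independent of $\cZ$.

Rescale the time interval to $[0,1]$. Let $\mathcal K$ be the set of functions that obey these two bounds, with $C_2$ adjusted to the rescaling. It is convex and compact in $C([0,1];H^{k-1})$. For $\cZ\in\mathcal K$ we have
\begin{equation}\label{expand}
\cU=\alpha\Re(e^{\mu s}\phi_\gamma)+O(\alpha^2),\qquad
\Xi_1+i\Xi_2:=\log(1+\Xi)=\sT\Re\mu+i\varsigma+O(\alpha).
\end{equation}
By compactness and uniqueness, $(\cU,\Xi)$ depends continuously on $(\cZ,\gamma,\varsigma)$. Consider the map
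\[
(\cZ,\gamma,\varsigma)\mapsto\big(\cU,\ \operatorname{proj}(\gamma-\Xi_1),\ \operatorname{proj}(\varsigma-\Xi_2)\big),
\]
where $\operatorname{proj}$ denotes the nearest point of the corresponding parameter interval. Schauder's theorem gives a fixed point.

Let $\alpha$ be small. By \eqref{expand} and Proposition \ref{prop:cross}(a), $\Xi_1$ is negative at $\gamma_-$ and positive at $\gamma_+$. Likewise, $\Xi_2$ has the sign of $\varsigma$ at $\pm\varsigma_0$. So the fixed point lies in the interior of the rectangle, and $\Xi=0$ there.

Thus $\cU=\cZ$ is a $\sT$-periodic solution of \eqref{pert}. By the equation it is of class $C^{k-3}$ in $(s,y)$. By \eqref{expand}, its first component at $y=0$ is not constant.

\subsection{Extension to the whole space}
We take the collapse time to be $T=0$. Put
\[
\mathsf b=\frac1{2-\gamma},\qquad t'=y^{-\mathsf b}=\tau r^{-\mathsf b},\qquad x'=\log r,
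\]
and write
\[
\big(\sqrt{P'(\varrho)},u\big)=r^{1-\mathsf b}(\tilde c,\tilde u),\qquad \Phi_r=r^{1-2\mathsf b}\tilde g .
\]
We add the equation $D_t(r^2\Phi_r)=0$ to the two fluid equations. Then $(\tilde c,\tilde u,\tilde g)$ solves a first order quasilinear hyperbolic system in $(t',x')$. Its coefficients are polynomials in $t'$ and the unknowns.

In characteristic form, the coefficients of $\partial_{t'}$ are $1+\mathsf bt'\tilde u$ and $1+\mathsf bt'(\tilde u\pm\tilde c)$. On the profile they equal $\mathsf bW/y$ and $\mathsf b(W\pm c)/y$. These are positive for $y>y_*$ and tend to $1$ as $y\to\infty$. So $t'$ can serve as the time variable in the supersonic region.

The Yahil profile is a solution of this system that does not depend on $x'$. We check that it is smooth up to $t'=0$. With $v=U/y$, the profile equations give
\[
\frac{y\rho'}\rho=-2\mathsf b+O(|v|+\rho+A^2),\qquad yv'=-\mathsf bv+O(v^2+\rho+A^2).
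\]
Since $v,\rho,A\to0$, they decay like powers of $y$. Then $y^{2\mathsf b}\rho$ has a positive limit and $v=O(y^{-\mathsf b})$.

Hence $(\tilde c,\tilde u,\tilde g)$ is bounded as $t'\to0$, and $\tilde c$ has a positive limit. It solves an ordinary differential equation that is regular at $t'=0$, so it is smooth on the closed interval. The bounds are uniform on $[\gamma_-,\gamma_+]$ by continuous dependence.

On the surface $y=R+\frac12$, the periodic solution provides data that are periodic in $x'$. They are $O(\alpha)$-close to those of the profile in $C^{k-3}$. For small $\alpha$, continuous dependence for hyperbolic systems \cite{Kato} gives a solution up to $t'=0$. It is periodic in $x'$, has $\tilde c>0$, and is of class $C^{k-5}$. By uniqueness, it agrees with the solution on the ball for $R+\frac12\le y\le Y$.

Finally, the defect $\mathsf e=(r^2\Phi_r)_r-r^2\varrho$ solves $\mathsf e_t+(u\,\mathsf e)_r=0$ and vanishes on the initial surface. So the Poisson equation holds everywhere. Since $k$ was arbitrary, Theorem \ref{thm3} is proved.\qed

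\end{document}
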